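\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\dd}{{\rm d}}
\newcommand{\Lip}{{\rm Lip}_\theta}
\newcommand{\Mmax}{M_{\rm max}}
\newcommand{\hspec}{h_{\rm spec}^\bot}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title[Stable maximizing measures of positive entropy]
{Ergodic optimization for regular functions:\\
stable maximizing measures of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a chaotic dynamical system and a typical regular function, the maximizing
measure is expected to have low complexity, and at the very least zero entropy.
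We show that this expectation fails outside uniform hyperbolicity. Every
aperiodic ergodic system of finite entropy, a Bernoulli shift for instance, is
isomorphic to the unique maximizing measure of all members of a non-empty open
set of $C^\infty$ functions, for a $C^\infty$ attractor in dimension three that
is topologically conjugate to a hyperbolic toral automorphism. For H\"older and
Lipschitz functions, the same happens for a $C^\infty$ diffeomorphism of the
four-torus that is topologically conjugate to an Anosov diffeomorphism. For
subshifts with Bowen's specification property we find the exact threshold: a
generic function whose variations decay like $\theta^n$ has only maximizing
measures of entropy at most $\log(1/\theta)$, and every smaller positive value
occurs on an open set of functions for some such subshift. The upper bound
extends to the H\"older category a theorem of Shinoda, Takahasi and Yamamoto on
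continuous functions on non-Markov shifts.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a continuous map of a compact metric space $X$, and write $M(X,T)$
for the set of its invariant Borel probability measures, with the weak*
topology. For a continuous function $f\colon X\to\RR$, ergodic optimization
studies the quantity
\[\Lambda_T(f)=\max\left\{\int f\dd\mu\colon\mu\in M(X,T)\right\}\]
and the set $\Mmax(f)$ of measures that realize it, the {\it $f$-maximizing
measures}. Its central question is how complicated these measures can be when
$T$ is chaotic and $f$ is typical.

The expected answer goes back to Hunt and Ott \cite{HO96} and to Yuan and Hunt
\cite{YH99}. Bochi \cite{Boc18} gave it a general, deliberately flexible form:
{\it for chaotic systems and typical regular functions, maximizing measures have
low complexity}. In the strong form of this conjecture low complexity means
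periodicity, and in the weak form it means zero entropy. Under uniform
hyperbolicity much has been proved. Morris \cite{Mor08} obtained zero entropy
for generic H\"older functions on Markov shifts. Periodicity was then
established by Contreras \cite{Con16} for expanding maps, and by Huang, Lian,
Ma, Xu and Zhang \cite{HLMXZ} for Anosov diffeomorphisms and Axiom~A attractors.
For smooth functions and for probabilistic notions of typicality, see
\cite{GSZ25,HKL26}.

For merely continuous functions periodicity is lost, but zero entropy survives.
Under Bowen's specification property the maximizing measure of a generic
continuous function has zero entropy \cite{Bre08,Mor10}. Shinoda, Takahasi and
Yamamoto \cite{STY} extended this to non-Markov shifts, where the generic
entropy is bounded by the obstruction entropy to specification. Maximizing
measures of positive entropy do exist, and can occur for a dense set of
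functions \cite{Jen06,Shi18,STY}. However, under specification such functions
form a meagre set.

The notion that decides these conjectures negatively is the following. Let
$\mathcal F$ be a topological vector space of continuous functions on $X$. We
call $\mu\in M(X,T)$ {\it $\mathcal F$-stable} if there is a non-empty open set
$U\subset\mathcal F$ such that $\Mmax(f)=\{\mu\}$ for all $f\in U$. A property
that fails for a stable measure is neither generic nor prevalent. Huang,
Jenkinson, Xu and Zhang recently found non-periodic stable measures for
Lipschitz functions: the Morse measure on a subshift with dense periodic
measures \cite{HJXZ1}, and Sturmian measures on certain $\beta$-shifts
\cite{HJXZ2}. These measures have zero entropy, and the weak form of the
conjecture holds for every $\beta$-shift \cite{HJXZ2}. Uniquely ergodic systems
trivially have stable measures. But to our knowledge, no system with the
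specification property was known to have a stable measure of positive entropy.

\subsection{Statements of the results}
Our main result disproves the weak form of the conjecture for $C^\infty$ maps
and $C^\infty$ functions, in a system that is topologically indistinguishable
from a hyperbolic one. It shows that finiteness of entropy is the only
restriction on the isomorphism class of a stable measure. For $\alpha\in(0,1]$
let $C^{0,\alpha}$ be the space of $\alpha$-H\"older functions, with norm
$\|\cdot\|_{0,\alpha}$ the sum of the supremum norm and the H\"older constant.

\begin{thmA}
Let $\mathcal Z$ be an invertible ergodic measure-preserving transformation of a
non-atomic Lebesgue probability space, with finite entropy. There exist an
interval $I=[-\rho,\rho]$, a $C^\infty$ embedding $T$ of $X=\TT^2\times I$ into
its interior, and a measure $\mu\in M(X,T)$ isomorphic to $\mathcal Z$, such
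that the following statements hold:
\begin{itemize}
\item[(a)] The attractor $\Omega=\bigcap_{n\geq0}T^n(X)$ is the graph of a
continuous function on $\TT^2$, and the projection conjugates $T|_\Omega$ to a
hyperbolic automorphism of $\TT^2$. Moreover, $T$ is the endpoint of a
$C^\infty$ path of embeddings with uniformly hyperbolic attractors.
\item[(b)] Let $f_0(x,s)=-s$. Then $\Mmax(f_0+g)=\{\mu\}$ for every Lipschitz
function $g$ with sufficiently small $\|g\|_{0,1}$. In particular, $\mu$ is
$C^r$-stable for every $r\in\{1,2,\ldots,\infty\}$. It is also
$C^{0,\alpha}$-stable for every $\alpha\in(0,1]$.
\end{itemize}
\end{thmA}

By (a), the attractor is expansive and mixing, it has the shadowing and
specification properties, and its periodic measures are dense. The lift of Haar
measure to $\Omega$ is a Bernoulli physical measure whose basin has full volume.
Yet by (b), an open set of smooth functions is optimized only by, say, a
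Bernoulli shift of arbitrarily large prescribed entropy. The same is true near
$f_0$ in every finite-dimensional family of smooth functions through $f_0$.

In the H\"older and Lipschitz classes, the chaotic set can be taken to be a whole
closed manifold.

\begin{thmB}
Let $\mathcal Z$ be as in Theorem~A. There exist a $C^\infty$ diffeomorphism $T$
of $\TT^4$ and a measure $\mu\in M(\TT^4,T)$ isomorphic to $\mathcal Z$ such
that:
\begin{itemize}
\item[(a)] $T$ is topologically conjugate to a hyperbolic automorphism, and is
the endpoint of a $C^\infty$ path of Anosov diffeomorphisms.
\item[(b)] $\mu$ is $C^{0,\alpha}$-stable for every $\alpha\in(0,1]$.
\end{itemize}
\end{thmB}

The periodicity theorem of \cite{HLMXZ} applies at every other point of these
paths. So uniform hyperbolicity in that theorem cannot be replaced by its
topological consequences, even if one asks only for zero entropy. Our maps have
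an infinitely flat neutral direction and are exceptional among smooth maps. They
say nothing against conjectures in which the map is also typical, and we do not
know whether real-analytic examples exist.

Subshifts have no neutral directions, and there a threshold appears. Let $\Sigma$
be a one-sided subshift and $\theta\in(0,1)$. Let $\Lip(\Sigma)$ be the Banach
space of functions that are Lipschitz for the metric
$d_\theta(x,y)=\theta^{\min\{i\geq0\colon x_i\neq y_i\}}$. We write $h(\mu)$ for
measure-theoretic entropy, and $\hspec(\Sigma)$ for the obstruction entropy to
specification (see \S\ref{obst-sec}), which vanishes under Bowen's
specification property.

\begin{thmC}
Let $\Sigma$ be a one-sided subshift, let $\theta\in(0,1)$, and put
\[H_0=\max\{\hspec(\Sigma),\ \log(1/\theta)\}.\]
For every $H>H_0$, the set of $f\in\Lip(\Sigma)$ such that $h(\mu)<H$ for all
$\mu\in\Mmax(f)$ is open and dense. Hence, for a dense $G_\delta$ set of
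$f\in\Lip(\Sigma)$, every $f$-maximizing measure has entropy at most $H_0$.
\end{thmC}

Letting $\theta\to1$ recovers, for one-sided shifts, the generic bound of
\cite[Theorem~A(a)]{STY} for continuous functions. One might hope that the term
$\log(1/\theta)$ is an artifact of the proof, as it is for Markov shifts. In fact
it is sharp.

\begin{thmD}
Let $N\geq2$ and $0<h<\log N$. There exist a one-sided subshift $\Sigma$ on
$N+1$ symbols with Bowen's specification property, and an ergodic measure $\mu$
on $\Sigma$ with $h(\mu)=h$, such that $\mu$ is $\Lip(\Sigma)$-stable for every
$\theta<e^{-h}$ and for no $\theta>e^{-h}$.
\end{thmD}

Thus more regularity allows more entropy. We also characterize the measures that
can be stable on a subshift with specification (Proposition~\ref{char-prop}). In
contrast to Theorem~A, they are never weakly mixing, apart from point masses.

\subsection{Structure of the paper}
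Each stability statement comes from an inequality
\[\left|\int g\dd\nu-\int g\dd\mu\right|\leq C\|g\|\int\varphi\dd\nu
\quad\text{for all }\nu\in M(X,T),\]
where the penalty $\varphi\geq0$ vanishes on the support of $\mu$. This is the
known mechanism behind the stability of periodic measures \cite{YH99,BZ16}. The
difficulty is that a set of positive entropy in a hyperbolic system is shadowed
extremely well by periodic orbits with quite different statistics. We make such
shadowing expensive. A deviation from a given uniquely ergodic set pushes the
orbit along an extra coordinate, in which the return is so slow that tiny pushes
add up to a large penalty. The resulting estimate,
Proposition~\ref{key-prop}, is the core of Theorems~A and~B.

Several ingredients are borrowed. Slowing down a hyperbolic fixed point goes
back to Katok \cite{Kat79}, and the use of quadratic forms to Lewowicz
\cite{Lew80}. The perturbation in the proof of Theorem~C adapts that of Morris
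\cite{Mor08}. For Theorem~D, the separator symbol and the role of cohomological
rigidity come from \cite{HJXZ1,HJXZ2}, and the block construction is in the
tradition of Hahn and Katznelson \cite{HK67}. What is new there is a subshift of
positive entropy on which all Lipschitz functions have bounded deviations.

In \S2 we collect preliminaries and prove Proposition~\ref{key-prop}. In \S3 we
prove Theorems~A and~B. In \S4 we prove Theorem~C and give applications, and in
\S5 we prove Theorem~D.

\section{Preliminaries}
In \S\ref{word-sec} and \S\ref{obst-sec} we fix symbolic notation and prove a
gluing lemma, which is used in \S4 and \S5. In \S\ref{ue-sec} we place the
system $\mathcal Z$ inside a toral automorphism. In \S\ref{key-sec} we prove the
main estimate. Throughout, $S_nf$ denotes the $n$-th Birkhoff sum of $f$.

\subsection{Subshift, word, language}\label{word-sec}
A one-sided subshift over a finite alphabet $\mathcal A$ is a non-empty closed
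set $\Sigma\subset\mathcal A^{\{0,1,\ldots\}}$ with $\sigma\Sigma\subset\Sigma$,
where $\sigma$ is the left shift. Its language $\LL(\Sigma)$ consists of the
finite words that occur in its points, including the empty word, and
$\LL_n(\Sigma)$ consists of those of length $n$. We write $|w|$ for the length of
$w$, and $[w]$ for the set of points that begin with $w$. The growth rate of
$\mathcal D\subset\LL(\Sigma)$ is
\[h(\mathcal D)=\limsup_{n\to\infty}\frac1n\log\#(\mathcal D\cap\LL_n(\Sigma)).\]
The norm $\|f\|_\theta$ on $\Lip(\Sigma)$ is the sum of the supremum norm and the
Lipschitz constant. If $x$ and $y$ begin with the same word of length $n$, then
\begin{equation}\label{dist-eq}
|S_nf(x)-S_nf(y)|\leq\|f\|_\theta/(1-\theta).
\end{equation}

\subsection{Obstruction entropy to specification}\label{obst-sec}
We follow Climenhaga and Thompson \cite{CT13,CT14}, in the formulation of
\cite{STY}. A collection $\mathcal G\subset\LL(\Sigma)$ has {\it
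(W)-specification} with gap size $t$ if, for any finitely many words
$v^{(1)},\ldots,v^{(m)}\in\mathcal G$, there are words $w^{(i)}$ of length at
most $t$ with $v^{(1)}w^{(1)}\cdots w^{(m-1)}v^{(m)}\in\LL(\Sigma)$. Given a
decomposition $\LL(\Sigma)=\mathcal C^p\mathcal G\mathcal C^s$, let
$\mathcal G^M$ be the set of words $vwv'\in\LL(\Sigma)$ with $v\in\mathcal C^p$,
$w\in\mathcal G$, $v'\in\mathcal C^s$ and $|v|,|v'|\leq M$. Then
$\hspec(\Sigma)$ is the infimum of $h(\mathcal C^p\cup\mathcal C^s)$ over the
decompositions for which every $\mathcal G^M$ has (W)-specification.

For a word $v$, let $E_k(v)$ be the clopen set of points whose first $k$ symbols
do not form a subword of $v$.

\begin{lemma}\label{glue-lem}
Let $\mathcal G\subset\LL(\Sigma)$ have (W)-specification with gap size $t$, let
$f\in\Lip(\Sigma)$, and put $C=((1-\theta)^{-1}+2t)\|f\|_\theta$. For every
$v\in\mathcal G$ of length $n\geq1$ and every $x\in[v]$, there exist
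$\nu\in M(\Sigma,\sigma)$ and $\ell\in[n,n+t]$ such that
\[\int f\dd\nu-\Lambda_\sigma(f)\geq\frac{S_nf(x)-n\Lambda_\sigma(f)-C}{\ell},
\qquad\nu(E_k(v))\leq\frac{k+t}{n}\ \text{ for all }k\geq1.\]
In particular, $S_nf(x)\leq n\Lambda_\sigma(f)+C$.
\end{lemma}

\begin{proof}
By compactness, $\Sigma$ contains a point $z=vw^{(1)}vw^{(2)}\cdots$ with all
$|w^{(i)}|\leq t$. Consider the empirical measures of $z$ up to the end of
$w^{(m)}$. Along a subsequence they converge to an invariant measure $\nu$, and
the mean length of the blocks $vw^{(i)}$ converges to some $\ell\in[n,n+t]$. By
\eqref{dist-eq}, the sum of $f-\Lambda_\sigma(f)$ over each block is at least
$S_nf(x)-n\Lambda_\sigma(f)-C$. Each block contains at most $k+t$ visits to
$E_k(v)$. This proves the two inequalities. The last assertion follows from
$\int f\dd\nu\leq\Lambda_\sigma(f)$.
\end{proof}

\subsection{Uniquely ergodic sets in the torus}\label{ue-sec}
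Let $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with
eigenvalues $\lambda>1$ and $\lambda^{-1}$, and orthonormal eigenvectors $e_u$,
$e_s$. We write $y=ue_u+se_s\in\RR^2$ as $(u,s)$, and use the same coordinates
near $0\in\TT^2$.

\begin{lemma}\label{ue-lem}
Let $\mathcal Z$ be as in Theorem~A. There exist a power $A=B^k$, $k\geq1$, and a
closed $A$-invariant set $Y\subset\TT^2$ that carries a unique $A$-invariant
probability measure $m$, such that $(Y,A,m)$ is isomorphic to $\mathcal Z$.
\end{lemma}

\begin{proof}
By Krieger's theorem \cite{Kri72}, every ergodic automorphism of a non-atomic
Lebesgue space with finite entropy is isomorphic to a uniquely ergodic two-sided
subshift on finitely many symbols, say $N$. The fixed point of $B$ has a
transverse homoclinic point. By Smale's homoclinic theorem \cite{KH95}, some
power of $B$ has a closed invariant set conjugate to the full shift on $N$
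symbols.
\end{proof}

\subsection{Drift along a neutral direction}\label{key-sec}
Let $A$, $Y$, $m$ be as in Lemma~\ref{ue-lem}. Points of $\TT^2\times\TT^2$ are
written $(x,y)$, and we put $\mu=m\times\delta_0$. Let $\rho\in(0,1/10)$, and put
\[Q=\TT^2\times[-\rho,\rho]^2,\qquad
Q'=\TT^2\times[-\rho/2,\rho/2]\times[-\rho,\rho].\]
Define $r=\max\{|u|,|s|\}$ on $Q$, and $r=\rho$ outside $Q$.

\begin{prop}\label{key-prop}
Let $\tau\colon\TT^2\to[0,\infty)$ be continuous with $\tau^{-1}(0)=Y$, and let
$\mathcal K$ be a compact subset of the closed unit ball of $C(\TT^2)$. There
exist a non-decreasing function $\omega\colon(0,\infty)\to(0,1/2]$ and $C>0$ with
the following property. Let $T$ be a continuous map of $\TT^2\times\TT^2$ whose
first component is $Ax$. Suppose there are increasing functions
$a,b\colon\RR\to\RR$ that fix $0$ and satisfy:
\begin{itemize}
\item[(i)] $T(x,u,s)=(Ax,a(u),b(s)+\tau(x))\in Q$ for all $(x,u,s)\in Q'$;
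\item[(ii)] $T^{-1}(\TT^2\times[-\rho/4,\rho/4]^2)\subset Q'$;
\item[(iii)] $\max\{|a(t)-t|,|b(t)-t|\}\leq\omega(|t|)|t|$ for
$0<|t|\leq\rho/16$.
\end{itemize}
Then, for every $T$-invariant probability measure $\nu$, the restriction of $\nu$
to $\{r=0\}$ is a multiple of $\mu$, and
\[\left|\int g(x)\dd\nu(x,y)-\int g\dd m\right|\leq C\int r\dd\nu
\quad\text{for all }g\in\mathcal K.\]
\end{prop}

\begin{proof}
There are four steps. We first choose $\omega$. Next we show that the total drift
through a small box is negligible, because it must be balanced by the slow
motions $a$ and $b$. We deduce that an orbit with $r\approx2^{-j}$ mostly stays
at that scale, and close to $Y$, for long enough to equidistribute with error
$2^{-j}$. Finally we sum over the scales.

Put $\varepsilon_j=2^{-j}$. For $g\in\mathcal K$ put $\hat g=g-\int g\dd m$, so
that $|\hat g|\leq2$. We also regard $\hat g$ and $\tau$ as functions on
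$\TT^2\times\TT^2$.
\medskip

\noindent{\it Step~1: The choice of $\omega$.}
Since $Y$ is uniquely ergodic and $\mathcal K$ is compact, for each $j\geq0$
there is $n_j\geq1$ such that $|S_{n_j}\hat g|\leq\varepsilon_jn_j/2$ on $Y$ for
all $g\in\mathcal K$. The functions $S_{n_j}\hat g$, $g\in\mathcal K$, are
equicontinuous, and $\{\tau\leq t\}$ decreases to $Y$ as $t\to0$. So there is
$t_j\in(0,\varepsilon_j]$ such that
\begin{equation}\label{equi-eq}
|S_{n_j}\hat g(x)|\leq\varepsilon_jn_j\quad\text{whenever }\tau(x)\leq t_j
\text{ and }g\in\mathcal K.
\end{equation}
Choose a non-decreasing $\omega\colon(0,\infty)\to(0,1/2]$ with
$\omega(16\varepsilon_j)\leq\varepsilon_j\min\{\varepsilon_j/n_j,t_j\}$ for all
$j$, and put $\eta_j=\omega(4\varepsilon_j)$. Then
\begin{equation}\label{eta-eq}
n_j\eta_j/\varepsilon_j\leq\varepsilon_j\quad\text{and}\quad
\eta_{j-2}/t_j\leq\varepsilon_j\quad\text{for }j\geq2.
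\end{equation}
Fix $j_0$ with $4\varepsilon_{j_0}\leq\rho/16$. Let $T$ and $\nu$ be as in the
statement, and put $R=\int r\dd\nu$.
\medskip

\noindent{\it Step~2: The total drift.}
For $j\geq j_0$, let $\pi_j$ be the nearest point projection of $\RR$ onto
$[-2\varepsilon_j,2\varepsilon_j]$, and put
\[\phi_j(t)=\min\{1,\,2-|\pi_j(t)|/\varepsilon_j\}.\]
Thus $\phi_j=1$ on $[-\varepsilon_j,\varepsilon_j]$, $\phi_j=0$ outside
$(-2\varepsilon_j,2\varepsilon_j)$, and
$|\phi_j(t)-\phi_j(t')|\leq|\pi_j(t)-\pi_j(t')|/\varepsilon_j$. For all $t$ we
have
\begin{equation}\label{slow-eq}
|\pi_j(a(t))-\pi_j(t)|\leq\eta_j|t|,\qquad
|\pi_j(b(t))-\pi_j(t)|\leq\eta_j|t|.
\end{equation}
Indeed, for $|t|\leq4\varepsilon_j$ this follows from (iii). For
$|t|>4\varepsilon_j$, monotonicity and $\eta_j\leq1/2$ show that $a(t)$ and
$b(t)$ have the sign of $t$ and modulus at least $2\varepsilon_j$, so the
left-hand sides vanish.

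On $Q'$ define the non-negative function
\[D_j(x,u,s)=\phi_j(a(u))\bigl(\pi_j(b(s)+\tau(x))-\pi_j(b(s))\bigr).\]
Let $\Phi_j=\phi_j(u)(\pi_j(s)+2\varepsilon_j)$ on $Q$, and $\Phi_j=0$ outside
$Q$. This is a bounded non-negative Borel function that vanishes outside $Q'$.
Hence $\Phi_j\circ T-\Phi_j\geq0$ outside $Q'$. On $Q'$, (i) and \eqref{slow-eq}
give
\[\begin{split}\Phi_j\circ T-\Phi_j
&=D_j+\phi_j(a(u))\bigl(\pi_j(b(s))-\pi_j(s)\bigr)\\
&\qquad+\bigl(\phi_j(a(u))-\phi_j(u)\bigr)(\pi_j(s)+2\varepsilon_j)\\
&\geq D_j-\eta_j|s|-4\eta_j|u|\geq D_j-5\eta_jr.\end{split}\]
Since $\nu$ is invariant, integration yields
\begin{equation}\label{drift-eq}
\int_{Q'}D_j\dd\nu\leq5\eta_jR.
\end{equation}
\medskip

\noindent{\it Step~3: Orbits linger at each scale.}
Let $\chi_j=\phi_j(u)\phi_j(s)$ on $Q$, and $\chi_j=0$ outside $Q$. By (ii), both
$\chi_j$ and $\chi_j\circ T$ vanish outside $Q'$. On $Q'$, (i) and
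\eqref{slow-eq} give
$|\chi_j\circ T-\chi_j|\leq(D_j+2\eta_jr)/\varepsilon_j$. By \eqref{drift-eq},
\begin{equation}\label{var-eq}
\int|\chi_j\circ T-\chi_j|\dd\nu\leq7\eta_jR/\varepsilon_j.
\end{equation}

Now let $j\geq j_1:=j_0+2$. At a point where $\chi_j>0$ we have
$|u|,|s|<2\varepsilon_j$, and so $|a(u)|,|b(s)|\leq3\varepsilon_j$. Since
$\varepsilon_{j-2}=4\varepsilon_j$, it follows that $\phi_{j-2}(a(u))=1$ and
$D_{j-2}\geq\min\{\tau(x),5\varepsilon_j\}$. Therefore \eqref{drift-eq} and
\eqref{eta-eq} imply
\begin{equation}\label{bad-eq}
\nu\{\chi_j>0,\ \tau>t_j\}\leq5\eta_{j-2}R/t_j\leq5\varepsilon_jR.
\end{equation}
Letting $j\to\infty$, we get $\nu\{r=0,\ \tau>0\}=0$. So the restriction of $\nu$
to $\{r=0\}$ is its restriction to $Y\times\{0\}$. This set is mapped into itself
by $T$, which acts on it as $A$. The restriction is therefore invariant, and is a
multiple of $\mu$. In particular, $\int_{\{r=0\}}\hat g\dd\nu=0$.
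\medskip

\noindent{\it Step~4: The sum over scales.}
Put $\psi_j=\chi_j-\chi_{j+1}\geq0$. Then
\[1=(1-\chi_{j_1})+\sum_{j\geq j_1}\psi_j+\mathbf 1_{\{r=0\}},\]
and $r\geq\varepsilon_j/2$ wherever $\psi_j>0$. By \eqref{var-eq} we have
$\int|\psi_j\circ T-\psi_j|\dd\nu\leq21\eta_jR/\varepsilon_j$. For $0\leq i<n_j$,
the invariance of $\nu$ and \eqref{eta-eq} then give
\[\left|\int\psi_j\hat g\dd\nu-\int\psi_j\cdot\hat g\circ T^i\dd\nu\right|
\leq2\int|\psi_j\circ T^i-\psi_j|\dd\nu\leq42\varepsilon_jR.\]
Averaging over $i$, and using \eqref{equi-eq} and \eqref{bad-eq}, we obtain
\[\begin{split}\left|\int\psi_j\hat g\dd\nu\right|
&\leq42\varepsilon_jR+\varepsilon_j\int\psi_j\dd\nu
+2\nu\{\chi_j>0,\ \tau>t_j\}\\
&\leq52\varepsilon_jR+2\int r\psi_j\dd\nu.\end{split}\]
The sum of these terms over $j\geq j_1$ is at most $54R$. Finally
$1-\chi_{j_1}\leq r/\varepsilon_{j_1}$. Altogether
$|\int\hat g\dd\nu|\leq(54+2/\varepsilon_{j_1})R$, as required.
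\end{proof}

\section{On the proofs of Theorems A and B}
In \S\ref{fibre-sec} we deform $B$ so that its fixed point becomes as flat as
Proposition~\ref{key-prop} requires. In \S\ref{pfB-sec} we prove Theorem~B by
forming a skew product. In \S\ref{pfA-sec} we obtain Theorem~A by restricting
this skew product to an invariant hypersurface.

\subsection{A diffeomorphism of the fibre}\label{fibre-sec}
Put $c=\log\lambda>2/3$ and $\Psi_0(y)=c|y|^2/2$. The flow of the vector field
$(\partial_u\Psi_0,-\partial_s\Psi_0)$ is $B^t$. Fix $\delta>0$ so small that,
for each $t\in[0,1]$, the translates of the disc $\{\Psi_0\leq3\delta\}$ by the
vectors $B^tn$, $n\in\ZZ^2$, are pairwise disjoint. Fix $\rho\in(0,1/10)$ with
$[-2\rho,2\rho]^2\subset\{\Psi_0\leq\delta/2\}$.

Take $A$, $Y$, $m$ from Lemma~\ref{ue-lem}, and a $C^\infty$ function
$\tau\colon\TT^2\to[0,\rho/20]$ whose zero set is $Y$. Let
\[\mathcal K=\bigcup_{k\geq1}\{g\in C(\TT^2)\colon\|g\|_{0,1/k}\leq1/k\}.\]
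This is a union of compact sets that shrink to $0$, and so is compact. Let
$\omega$ be given by Proposition~\ref{key-prop}. Choose an even $C^\infty$
function $K\colon\RR\to\RR$ with $K(0)=0$ such that
\begin{equation}\label{K-eq}\begin{gathered}
0<K''(t)\leq1/3\ \text{ for }t\neq0,\qquad K''(t)=1/3\ \text{ for }|t|\geq\rho/4,\\
K''(t)\leq\omega(|t|/2)/2\ \text{ for }0<|t|\leq\rho/8.
\end{gathered}\end{equation}
Near $0$, one can take for $K''$ a sum of bump functions on dyadic shells, with
coefficients that decrease fast enough.

Put $\Psi_1(u,s)=K(u)+K(s)$, so that $0\leq\Psi_1\leq\Psi_0/2$. Let $\beta$ be an
even convex $C^\infty$ function with $\beta(t)=|t|$ for $|t|\geq\delta/2$. Define
a smoothed maximum of $\Psi_1+\delta$ and $\Psi_0$ by
\[\Psi=\tfrac12\bigl(\Psi_1+\delta+\Psi_0+\beta(\Psi_1+\delta-\Psi_0)\bigr).\]
Then $\Psi=\Psi_1+\delta$ on $\{\Psi_0\leq\delta/2\}$, and $\Psi=\Psi_0$ on
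$\{\Psi_0\geq3\delta\}$. Since $|\beta'|\leq1$ and $\beta''\geq0$, the Hessian of
$\Psi$ is at each point at least a convex combination of those of $\Psi_0$ and
$\Psi_1$. So on any line, the second derivative of $\Psi$ is positive except at
one point at most.

For $\varepsilon,t\in[0,1]$ put
\[W_{\varepsilon,t}(y)=\Psi_0(y)+(1-\varepsilon)\sum_{n\in\ZZ^2}(\Psi-\Psi_0)(y-B^tn).\]
The summands have disjoint supports, and $\Psi_0$ has constant Hessian. Hence
$W_{0,t}$ is strictly convex, and the Hessian of $W_{\varepsilon,t}$ is bounded
and is at least $\varepsilon c$ times the identity. Let $F_\varepsilon$ be the
map from time $0$ to time $1$ of the equation
\begin{equation}\label{ode-eq}
\dot u=\partial_uW_{\varepsilon,t},\qquad\dot s=-\partial_sW_{\varepsilon,t}.
\end{equation}
It is a $C^\infty$ diffeomorphism of $\RR^2$ that depends smoothly on
$\varepsilon$. If $y(t)$ solves \eqref{ode-eq} then so does $y(t)+B^tn$ for
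$n\in\ZZ^2$. Thus $F_\varepsilon(y+n)=F_\varepsilon(y)+Bn$, and $F_\varepsilon$
induces a diffeomorphism of $\TT^2$, which we denote by the same symbol. Put
$q(u,s)=u^2-s^2$.

\begin{lemma}\label{q-lem}
The following statements hold:
\begin{itemize}
\item[(a)] $q(F_0(y)-F_0(y'))>q(y-y')$ for all distinct $y,y'\in\RR^2$.
\item[(b)] For $\varepsilon>0$ there is $c_\varepsilon>0$ such that
$q(DF_\varepsilon(y)v)\geq q(v)+c_\varepsilon|v|^2$ for all $y,v\in\RR^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For two solutions of \eqref{ode-eq},
\[\frac{\dd}{\dd t}q(y-y')=2\langle\nabla W_{\varepsilon,t}(y)
-\nabla W_{\varepsilon,t}(y'),\,y-y'\rangle.\]
By strict convexity this is positive, which proves (a). Likewise, a solution
$v(t)$ of the variational equation satisfies
$\frac{\dd}{\dd t}q(v)\geq2\varepsilon c|v|^2$. Since $|v(t)|/|v(0)|$ is bounded
away from $0$ for $t\in[0,1]$, (b) follows.
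\end{proof}

Define diffeomorphisms of $\TT^4=\TT^2\times\TT^2$ by
\[T_\varepsilon(x,y)=(Ax,\,F_\varepsilon(y)+\tau(x)e_s),\qquad T=T_0.\]
Let $a$ and $b$ be the time-one maps of $\dot z=K'(z)$ and $\dot z=-K'(z)$
respectively.

\begin{lemma}\label{hyp-lem}
The map $T$ satisfies (i), (ii) and (iii) of Proposition~\ref{key-prop}.
Moreover, $b(\rho)=-b(-\rho)<4\rho/5$.
\end{lemma}

\begin{proof}
For $\varepsilon=0$, equation \eqref{ode-eq} reads $\dot u=K'(u)$,
$\dot s=-K'(s)$ on $[-2\rho,2\rho]^2$. As $|K'(z)|\leq|z|/3$, each coordinate
changes by a factor of at most $e^{1/3}<3/2$ in unit time, forwards or backwards.
Since $K'(z)\geq(z-\rho/4)/3$ for $z\geq0$, we have
$b(\rho)\leq\rho/4+(3\rho/4)e^{-1/3}<4\rho/5$. Together with
$0\leq\tau\leq\rho/20$, this gives (i).

For (ii), let $y'\in[-\rho/4,\rho/4]^2$. Then $y'-\tau(x)e_s$ has
$|u|\leq\rho/4$ and $|s|\leq3\rho/10$. Its preimage under $F_0$ therefore has
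$|u|\leq\rho/4$ and $|s|\leq\rho/2$.

For (iii), let $0<|t|\leq\rho/16$. During unit time, both trajectories of $t$
stay in $\{|z|\leq3|t|/2\}$. There $|K'(z)|\leq(3|t|/2)\,\omega(|t|)/2$ by
\eqref{K-eq}.
\end{proof}

\subsection{Proof of Theorem~B}\label{pfB-sec}
The measure $\mu=m\times\delta_0$ is $T$-invariant and isomorphic to
$\mathcal Z$.

We begin with (a). A diffeomorphism of a closed manifold is Anosov if there is a
continuous non-degenerate quadratic form on the tangent bundle that strictly
increases, under the derivative, on every non-zero vector \cite{Lew80}. Fix
$\varepsilon>0$ and consider the form $Lq(\xi)+q(v)$, where $\xi$ is tangent to
the base and $v$ to the fibre. The form $q(A\xi)-q(\xi)$ is positive definite. By
Lemma~\ref{q-lem}(b), the increment under $DT_\varepsilon$ is at least
\[c'L|\xi|^2+c_\varepsilon|v|^2-C'|\xi||v|-C'|\xi|^2,\]
with positive constants $c'$, $C'$ independent of $L$. This is positive definite
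for large $L$. So $T_\varepsilon$ is Anosov for every $\varepsilon\in(0,1]$.

Next we conjugate $T$ to $A\times B$. The function
$p(x,y)=F_0(y)-By+\tau(x)e_s$ is $\ZZ^2$-periodic in $y\in\RR^2$, and so defines a
continuous map $p=(p_u,p_s)\colon\TT^4\to\RR^2$. Define
$\zeta=(\zeta_u,\zeta_s)$ by
\[\zeta_u=\sum_{n\geq0}\lambda^{-n-1}p_u\circ T^n,\qquad
\zeta_s=-\sum_{n\geq0}\lambda^{-n}p_s\circ T^{-n-1}.\]
Then $B\zeta=p+\zeta\circ T$. Hence $\Theta(x,y)=(x,y+\zeta(x,y))$ satisfies
$\Theta\circ T=(A\times B)\circ\Theta$. The map $\Theta$ is onto, because it is
homotopic to the identity.

Suppose that two distinct points have the same image under $\Theta$. They lie
over the same $x$, and their second coordinates have lifts $y\neq y'$ with
$y+\zeta(x,y)=y'+\zeta(x,y')$. Let $v_n\neq0$, $n\in\ZZ$, be the difference of
their orbits in $\TT^2\times\RR^2$. Then $|v_n|\leq2\sup|\zeta|$. The translation
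by $\tau(x)e_s$ cancels in the difference, so $q(v_n)$ is strictly increasing by
Lemma~\ref{q-lem}(a). As it is bounded, its increments tend to $0$ as
$n\to\pm\infty$. The function $q(F_0(y+v)-F_0(y))-q(v)$ is continuous, periodic
in $y$, and positive for $v\neq0$. Hence $v_n\to0$, and $q(v_n)\to0$, as
$n\to\pm\infty$. This contradicts the strict monotonicity. So $\Theta$ is a
homeomorphism, and (a) is proved.

For (b), let $|y|$ denote the distance from $y$ to $0$ in $\TT^2$, and let
$\alpha\in(0,1]$. We have $r\leq|y|\leq|y|^\alpha$. Fix an integer
$k\geq1/\alpha$. If $g\in C^{0,\alpha}$ is non-zero, then
$g(\cdot,0)/(k\|g\|_{0,\alpha})\in\mathcal K$, and
$|g(x,y)-g(x,0)|\leq\|g\|_{0,\alpha}|y|^\alpha$. By Lemma~\ref{hyp-lem} and
Proposition~\ref{key-prop}, with $C_\alpha=Ck+1$,
\begin{equation}\label{main-eq}
\left|\int g\dd\nu-\int g\dd\mu\right|\leq
C_\alpha\|g\|_{0,\alpha}\int|y|^\alpha\dd\nu
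\quad\text{for all }\nu\in M(\TT^4,T).
\end{equation}
Let $f=-|y|^\alpha+g$ with $\|g\|_{0,\alpha}<1/C_\alpha$. Then
$\int f\dd\nu<\int f\dd\mu$ unless $\int|y|^\alpha\dd\nu=0$. In the latter case
$\nu$ is carried by $\{r=0\}$, and $\nu=\mu$ by Proposition~\ref{key-prop}. Hence
$\Mmax(f)=\{\mu\}$ for all $f$ in a ball of $C^{0,\alpha}$. \qed

\subsection{Proof of Theorem~A}\label{pfA-sec}
Let $I=[-\rho,\rho]$, and identify $X=\TT^2\times I$ with the subset $\{u=0\}$ of
$Q$. On it,
\[T_\varepsilon(x,s)=(Ax,\,b_\varepsilon(s)+\tau(x)),\]
where $b_\varepsilon$ is the time-one map of
$\dot z=-(1-\varepsilon)K'(z)-\varepsilon cz$. Since
$|b_\varepsilon(\pm\rho)|\leq b(\rho)<4\rho/5$, each $T_\varepsilon$ embeds $X$
into its interior. For $\varepsilon>0$, the tangent bundle of $X$ along the
attractor is an invariant subbundle for the Anosov diffeomorphism
$T_\varepsilon$. So this attractor is uniformly hyperbolic.

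Now let $\varepsilon=0$. The fibres of $\Omega$ over $\TT^2$ are non-empty compact
intervals, and $T$ maps the fibre over $x$ onto the fibre over $Ax$. By
compactness some fibre has maximal length. Since $0<b'(s)<1$ for $s\neq0$, the
map $b$ strictly shortens every non-degenerate interval. If the maximal length
were positive, the preceding fibre would be longer. Hence $\Omega$ is a compact
graph, that is, the graph of a continuous function. The projection conjugates
$T|_\Omega$ to $A$, which proves (a).

The set $\TT^2\times[0,\rho]$ is mapped into itself, so it meets every fibre of
$\Omega$. Thus $s\geq0$ on $\Omega$, and $|y|=s$ almost everywhere for every
$\nu\in M(X,T)$. Such a $\nu$ is also an invariant measure on $\TT^4$, and the
derivation of \eqref{main-eq} applies to it with $g$ defined only on $X$. As in
\S\ref{pfB-sec}, it follows that $\mu$ is the unique maximizing measure of
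$-|s|^\alpha+g$ whenever $\|g\|_{0,\alpha}<1/C_\alpha$. For $\alpha=1$, the
functions $-|s|$ and $f_0=-s$ agree on $\Omega$. This proves (b). \qed

\section{H\"older functions on subshifts}
In \S\ref{pfC-sec} we prove Theorem~C. In \S\ref{ex-sec} we apply it to
continuous functions, and show that the term $\hspec(\Sigma)$ in it is needed.

\subsection{Proof of Theorem~C}\label{pfC-sec}
Let $H>H_0$, and put
\[U_H=\{f\in C(\Sigma)\colon h(\mu)<H\text{ for all }\mu\in\Mmax(f)\}.\]
If $f_i\to f$ uniformly and $\mu_i\in\Mmax(f_i)$, then every limit point of
$(\mu_i)$ is $f$-maximizing. Since entropy is upper semicontinuous, $U_H$ is open
in $C(\Sigma)$. It remains to approximate a given $f\in\Lip(\Sigma)\setminus U_H$
by elements of $U_H$ in the norm $\|\cdot\|_\theta$. Put
$\Lambda=\Lambda_\sigma(f)$.
\medskip

\noindent{\it Step~1: Long good words that are almost optimal.}
By the ergodic decomposition, there is an ergodic $\mu\in\Mmax(f)$ with
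$h(\mu)\geq H>\hspec(\Sigma)$. Take a decomposition as in \S\ref{obst-sec} and a
number $h'$ with $h(\mathcal C)<h'<h(\mu)$, where
$\mathcal C=\mathcal C^p\cup\mathcal C^s$. We work in the two-sided natural
extension of $\mu$. By the Shannon--McMillan--Breiman theorem, almost surely the
words $x_0\cdots x_{n-1}$ and $x_{-n}\cdots x_{-1}$ have measure at most
$e^{-nh'}$ for all large $n$. The words in $\mathcal C$ of length $n$ with measure
at most $e^{-nh'}$ have total measure summable in $n$. By the Borel--Cantelli
lemma, there are $M$ and a set $\Gamma$ of positive measure such that for
$x\in\Gamma$ and $n>M$, neither $x_0\cdots x_{n-1}$ nor $x_{-n}\cdots x_{-1}$
belongs to $\mathcal C$.

Atkinson's theorem \cite{Atk76} states that the Birkhoff sums of an integrable
function with zero mean over an ergodic automorphism are recurrent. Applied to
$f-\Lambda$, it gives arbitrarily large $n$ and points
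$x\in\Gamma\cap\sigma^{-n}\Gamma$ with $|S_nf(x)-n\Lambda|<1$. The word
$v=x_0\cdots x_{n-1}$ has no prefix or suffix in $\mathcal C$ of length greater
than $M$. Hence $v\in\mathcal G^M$. By Lemma~\ref{glue-lem} there is an invariant
measure $\nu$ with
\[\int f\dd\nu\geq\Lambda-\frac{C+1}{n},\qquad
\nu(E_k(v))\leq\frac{k+t}{n}\ \text{ for all }k,\]
where $C$ and $t$ do not depend on $n$.
\medskip

\noindent{\it Step~2: The perturbation.}
Fix $H'$ with $\log(1/\theta)<H'<H$, and fix $\varepsilon\in(0,1)$. Put
\[k=\lceil(\log n)/H'\rceil,\qquad g=-\varepsilon\theta^k\mathbf 1_{E_k(v)}.\]
Then $\|g\|_\theta\leq2\varepsilon$. For large $n$ we have $(k+t)\theta^k\leq1$,
and so $\int(f+g)\dd\nu\geq\Lambda-(C+2)/n$. Any $\nu'\in\Mmax(f+g)$ satisfies
$\int f\dd\nu'\leq\Lambda$, and therefore
\[\nu'(E_k(v))\leq\frac{C+2}{\varepsilon n\theta^k}=:\delta_n.\]
Since $H'>\log(1/\theta)$, we have $\delta_n\to0$. The word $v$ has at most $n$
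subwords of length $k$. Estimating the entropy of the partition into
$k$-cylinders, we get
\[h(\nu')\leq\frac{\log2+\log n}{k}+\delta_n\log\#\mathcal A
\leq H'+\frac{\log2}{k}+\delta_n\log\#\mathcal A.\]
This is less than $H$ for large $n$. So $f+g\in U_H$, and density is proved. The
last assertion of Theorem~C follows by intersecting the sets $U_{H_0+1/i}$,
$i\geq1$. \qed

\subsection{Examples and applications}\label{ex-sec}

\subsubsection{Continuous functions}
Let $H>\hspec(\Sigma)$, and choose $\theta$ with $\log(1/\theta)<H$. Since
$\Lip(\Sigma)$ is dense in $C(\Sigma)$, the open set $U_H$ is dense in
$C(\Sigma)$. Hence a generic continuous function has only maximizing measures of
entropy at most $\hspec(\Sigma)$, as in \cite[Theorem~A(a)]{STY}.

\subsubsection{Coded shifts with prescribed obstruction entropy}
Let $H>0$, and let $Y$ be a uniquely ergodic subshift over $\mathcal A$ with
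entropy $H$ (see Proposition~\ref{bal-prop}). Take new symbols $\sharp$, $\flat$,
and a set $\mathcal E$ of more than $e^H$ further symbols. Let $\Sigma$ be the
subshift whose language consists of the subwords of concatenations of the
generators $e\in\mathcal E$ and $\sharp v\flat^{|v|}$, with $v\in\LL(Y)$
non-empty. Then $\htop(\Sigma)>H$.

Let $\mathcal G$ be the set of concatenations of generators, and let
$\mathcal C^p=\mathcal C^s$ be the set of subwords of generators, which has growth
rate $H$. The symbols in $\mathcal E\cup\{\sharp\}$ mark the beginnings of
generators. So, for each $M$, every word in $\mathcal G^M$ extends to a word in
$\mathcal G$ by adding boundedly many symbols on each side. Thus $\mathcal G^M$ has
(W)-specification, and $\hspec(\Sigma)\leq H$.

Let $f_0(x)=0$ if $x_0\in\mathcal A$, and $f_0(x)=-1$ otherwise. Every ergodic
measure other than that of $Y$ has $\int f_0\dd\nu\leq-1/2$. So the measure of $Y$
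is the unique maximizing measure of $f_0+g$ whenever $\sup|g|<1/4$, and it is
stable for every $\theta$. Letting $\theta\to1$ in Theorem~C gives
$\hspec(\Sigma)=H$. Hence the term $\hspec(\Sigma)$ in Theorem~C cannot be
lowered. We also see that every $H>0$ is the obstruction entropy of a subshift of
larger topological entropy, which complements \cite[Theorem~C]{STY}.

\section{Subshifts with specification and stable measures of positive entropy}
In \S\ref{char-sec} we characterize the measures that can be stable on a subshift
with specification. In \S\ref{bal-sec} we construct such measures with positive
entropy, and in \S\ref{pfD-sec} we deduce Theorem~D.

\subsection{Balanced subshifts}\label{char-sec}
We call a subshift $Y$ {\it $\theta$-balanced} if there are $\mu\in M(Y,\sigma)$
and $C>0$ such that
\begin{equation}\label{bal-eq}
\sup_{n\geq1}\,\sup_{y\in Y}\left|S_ng(y)-n\int g\dd\mu\right|\leq C\|g\|_\theta
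\quad\text{for all }g\in\Lip(Y).
\end{equation}
In that case $\mu$ is the only invariant probability measure on $Y$. For a new
symbol $\flat$, let $Y^\flat$ be the subshift of sequences all of whose subwords
not containing $\flat$ belong to $\LL(Y)$. If
$v^{(1)},\ldots,v^{(m)}\in\LL(Y^\flat)$, then the periodic sequence with period
$v^{(1)}\flat\cdots v^{(m)}\flat$ lies in $Y^\flat$, and each $\flat$ may be
repeated. So $Y^\flat$ has Bowen's specification property.

\begin{prop}\label{char-prop}
The following statements hold:
\begin{itemize}
\item[(a)] If $Y$ is $\theta$-balanced, then its invariant measure $\mu$ is the
unique maximizing measure of every function in a neighborhood of
$-\mathbf 1_{[\flat]}$ in $\Lip(Y^\flat)$.
\item[(b)] Conversely, suppose that $\LL(\Sigma)$ has (W)-specification and that
$\mu$ is $\Lip(\Sigma)$-stable. Then the support of $\mu$ is $\theta$-balanced,
and $\mu$ is not weakly mixing unless it is a point mass.
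\end{itemize}
\end{prop}

\begin{proof}
(a) Let $g\in\Lip(Y^\flat)$ and $x\in Y^\flat$. Suppose that $\flat$ occurs $l$
times in $x_0\cdots x_{n-1}$. These occurrences cut the word into at most $l+1$
words of $\LL(Y)$, each of which begins a point of $Y$. By \eqref{dist-eq} and
\eqref{bal-eq},
\[\left|S_ng(x)-n\int g\dd\mu\right|\leq C'(l+1)\|g\|_\theta,\qquad
C'=C+(1-\theta)^{-1}+2.\]
Integrate with respect to $\nu\in M(Y^\flat,\sigma)$, divide by $n$, and let
$n\to\infty$. This gives
\[\left|\int g\dd\nu-\int g\dd\mu\right|\leq C'\|g\|_\theta\,\nu([\flat]).\]
If $\nu([\flat])=0$, then $\nu$ is carried by $Y$ and equals $\mu$. Hence
$\Mmax(-\mathbf 1_{[\flat]}+g)=\{\mu\}$ whenever $\|g\|_\theta<1/C'$.

(b) Let $Y$ be the support of $\mu$, and let $f\in\Lip(\Sigma)$ be any function
maximized by $\mu$. Put $\hat f=f-\int f\dd\mu$. By Lemma~\ref{glue-lem}, the
function $V=\sup_{n\geq0}S_n\hat f$ is bounded. It satisfies
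$V\geq\hat f+V\circ\sigma$, and integration shows that equality holds
$\mu$-almost everywhere. So the sums $S_n\hat f$ are uniformly bounded almost
everywhere, and by continuity on $Y$.

Now let $g\in\Lip(Y)$, and extend it to a Lipschitz function on $\Sigma$. By
stability, $\mu$ maximizes both $f$ and $f+\varepsilon g$ for some $f$ and some
$\varepsilon>0$. Hence the left-hand side of \eqref{bal-eq} is finite. The uniform
boundedness principle provides the constant $C$.

Finally, take $g=\mathbf 1_{[w]}$, and put $V=\limsup_n(S_ng-n\mu([w]))$ on $Y$.
Then $g-\mu([w])=V-V\circ\sigma$. Since $g$ is integer-valued, $e^{2\pi iV}$ is an
eigenfunction with eigenvalue $e^{2\pi i\mu([w])}$. If $\mu$ is weakly mixing,
then $\mu([w])\in\{0,1\}$ for every $w$, and $\mu$ is a point mass.
\end{proof}

\subsection{Balanced subshifts with positive entropy}\label{bal-sec}

\begin{prop}\label{bal-prop}
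Let $N\geq2$ and $0<h<\log N$. There is a subshift $Y$ on $N$ symbols with
$\htop(Y)=h$ that is $\theta$-balanced for every $\theta<e^{-h}$.
\end{prop}

\begin{proof}
We build $Y$ from blocks of length $n_j=2^j$. All blocks of level $j$ will have
exactly the same statistics up to a word length proportional to $j$. The
pigeonhole principle achieves this at a summable cost in entropy.
\medskip

\noindent{\it Step~1: The selection of blocks.}
Put $h_j=h+(\log N-h)/(j+1)$. We construct sets $\mathcal W_j$ of words of length
$n_j$ with $\#\mathcal W_j=\lceil e^{n_jh_j}\rceil$. Let $Y_j$ denote the subshift
consisting of all shifts of infinite concatenations of words in $\mathcal W_j$.
Let $\mathcal W_0$ be the alphabet.

Given $\mathcal W_{j-1}$, let $k_j$ be the largest $k\in\{1,\ldots,n_j\}$ such
that
\begin{equation}\label{k-eq}
2\,\#\LL_k(Y_{j-1})\log(n_j+1)\leq n_j(h_{j-1}-h_j)=\frac{2^j(\log N-h)}{j(j+1)},
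\end{equation}
and let $k_j=0$ if there is no such $k$. Consider the words $w=vv'$ with
$v,v'\in\mathcal W_{j-1}$. There are at least $e^{n_jh_{j-1}}$ of them. The {\it
type} of $w$ consists of its prefix of length $k_j$, together with the number of
occurrences of each word of length $k_j$ that start in the first $n_j$ positions
of $www\cdots\in Y_{j-1}$. If $k_j=0$ there is only one type. Otherwise, with
$P=\#\LL_{k_j}(Y_{j-1})$, the number of types is at most
\[P(n_j+1)^P\leq(n_j+1)^{2P}\leq e^{n_j(h_{j-1}-h_j)}.\]
So some type is shared by at least $e^{n_jh_j}$ words. Let $\mathcal W_j$ consist
of $\lceil e^{n_jh_j}\rceil$ of them.

The subshifts $Y_j$ decrease. Put $Y=\bigcap_jY_j$. We have
$\htop(Y_j)=n_j^{-1}\log\#\mathcal W_j\to h$. For each $k$ the sets $\LL_k(Y_j)$
eventually equal $\LL_k(Y)$. Hence
\[\htop(Y)=\inf_k\inf_j\frac1k\log\#\LL_k(Y_j)=\inf_j\htop(Y_j)=h.\]
\medskip

\noindent{\it Step~2: The growth of $k_j$.}
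Let $\theta<e^{-h}$, and choose $h<h''<h'<\log(1/\theta)$. Fix $i$ with
$\htop(Y_i)<h''$. There is $C_0$ such that
$\#\LL_k(Y_{j-1})\leq\#\LL_k(Y_i)\leq C_0e^{kh''}$ for all $j>i$ and all $k$. Put
$\ell_j=\lfloor j\log2/h'\rfloor$. Then
$\#\LL_{\ell_j}(Y_{j-1})\leq C_02^{jh''/h'}$, so $k=\ell_j$ satisfies
\eqref{k-eq} for large $j$. Hence there is $j_0$ such that
$1\leq\ell_j\leq k_j$ for all $j\geq j_0$.
\medskip

\noindent{\it Step~3: Bounded deviations.}
Fix $\mu\in M(Y,\sigma)$. Let $j\geq j_0$, and let $\varphi$ be a function on the
full shift that depends only on the first $\ell_j$ symbols. All words in
$\mathcal W_j$ have the same type, and in particular the same prefix of length
$k_j$. So in any infinite concatenation of such words, the sum of $\varphi$ over a
block is the same for every block. Call it $n_j\bar\varphi$. An orbit segment in
$Y$ consists of complete blocks and at most two incomplete ones. Therefore
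\begin{equation}\label{block-eq}
|S_n\varphi(y)-n\bar\varphi|\leq4n_j\sup|\varphi|\quad\text{for all }y\in Y,\ n\geq1,
\end{equation}
and it follows that $\bar\varphi=\int\varphi\dd\mu$.

Let $g\in\Lip(Y)$. Let $g_j(x)$ be the minimum of $g$ over the points of $Y$ that
share their first $\ell_j$ symbols with $x$. On $Y$ we have
\[g=g_{j_0}+\sum_{j>j_0}(g_j-g_{j-1}),\qquad
|g_j-g_{j-1}|\leq\theta^{\ell_{j-1}}\|g\|_\theta.\]
Extend each term by zero to the cylinders of length $\ell_j$ that miss $Y$, and
apply \eqref{block-eq} to it. We obtain \eqref{bal-eq} with
\[C=4\cdot2^{j_0}+4\sum_{j>j_0}2^j\theta^{\ell_{j-1}}.\]
The series converges, because $h'<\log(1/\theta)$ means that
$2\theta^{(\log2)/h'}<1$.
\end{proof}

\subsection{Proof of Theorem~D}\label{pfD-sec}
Take $Y$ from Proposition~\ref{bal-prop}, and let $\mu$ be its unique invariant
measure. It is ergodic, and $h(\mu)=h$ by the variational principle. The subshift
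$\Sigma=Y^\flat$ has $N+1$ symbols and Bowen's specification property. By
Proposition~\ref{char-prop}(a), $\mu$ is $\Lip(\Sigma)$-stable for every
$\theta<e^{-h}$. If $\theta>e^{-h}$, then
$h>\max\{\hspec(\Sigma),\log(1/\theta)\}$ since $\hspec(\Sigma)=0$. By Theorem~C
with $H=h$, the functions maximized by $\mu$ form a nowhere dense subset of
$\Lip(\Sigma)$. So $\mu$ is not stable. \qed

\end{document}
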